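\documentclass[11pt]{amsart}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}
\usepackage{hyperref}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\mc}{\mathcal}
\newcommand{\sq}{\subseteq}
\newcommand{\x}{\times}
\newcommand{\g}{\gamma}
\newcommand{\om}{\omega}
\newcommand{\Aut}{\mathrm{Aut}}
\newcommand{\Fix}{\mathrm{Fix}}
\newcommand{\Min}{\mathrm{Min}}
\newcommand{\Ax}{\mathrm{Ax}}
\newcommand{\lk}{\mathrm{lk}}

\begin{document}

\title{Automorphism growth in special groups and undistorted subgroups of right-angled Artin groups}
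\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a compact special group or a finitely generated Coxeter group, and let $\varphi\in\Aut(G)$. We show that, under iteration of $\varphi$, the word length and the conjugacy length of every element grow exactly like $n^p\lambda^n$, with $p\in\N$ and $\lambda$ a weak Perron number, and that only finitely many pairs $(p,\lambda)$ occur. For word length and stable length, the same holds in every finitely generated group that virtually embeds in a right-angled Artin group without distortion.
\end{abstract}

\maketitle

\section{Introduction}

Consider a finitely generated group $G$ with a word length $|\cdot|$. The \emph{conjugacy length} and the \emph{stable length} of an element $g\in G$ are
\[ \|g\|:=\min_{h\in G}|hgh^{-1}|, \qquad\qquad |g|_\infty:=\lim_{m\to\infty}|g^m|/m .\]
We are interested in the behaviour of these lengths along the orbits $n\mapsto\varphi^n(g)$ of an automorphism $\varphi\in\Aut(G)$. For non-negative sequences, we write $a_n\preceq b_n$ if $a_n\leq C(1+b_n)$ for some constant $C$, and $a_n\sim b_n$ if also $b_n\preceq a_n$. The equivalence class of a sequence is its \emph{growth rate}. Following \cite{CHHL}, a sequence is \emph{PolExp} if it is equivalent to $n^p\lambda^n$ for some $p\in\N$ and $\lambda\geq1$.

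Automorphisms of free abelian groups, surface groups and free groups have finitely many growth rates, all of them PolExp \cite{Thurston,Levitt}. Coulon, Hilion, Horbez and Levitt extended this to toral relatively hyperbolic groups \cite{CHHL}. It fails for general groups; see \cite{Coulon} and \cite[Example~2.8]{Fio26}.

Beyond relative hyperbolicity, the main results are due to Fioravanti \cite{Fio25}, using the combination theorems of \cite{Fio26}. They concern the compact special groups of Haglund and Wise \cite{HW08}. For an arbitrary automorphism, he proves that the top exponential rate is a weak Perron number, and that growth is bounded by a polynomial when this number is $1$. For coarse-median preserving automorphisms, he proves that the super-polynomial growth rates of conjugacy classes are PolExp and finite in number. This leaves open the growth of individual elements under a general automorphism, and even the exact form of the top rate. It also leaves open, already for right-angled Coxeter groups, whether sub-polynomial rates are polynomial and whether there are finitely many of them. We settle these problems in a much larger class of groups.

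\begin{thm}\label{thm:main}
Let $G$ be a finitely generated group with a finite-index subgroup that is isomorphic to an undistorted subgroup of a right-angled Artin group, and let $\varphi\in\Aut(G)$. There is a finite set $\Lambda$ of pairs $(p,\lambda)$, with $p\in\N$ and $\lambda\geq1$ a weak Perron number, with the following property. For every $g\in G$, each of the sequences $|\varphi^n(g)|$ and $|\varphi^n(g)|_\infty$ is equivalent to $n^p\lambda^n$ for some $(p,\lambda)\in\Lambda$.
\end{thm}

The theorem applies to all virtually compact special groups. It requires neither cocompactness nor finite presentability, and there is no restriction on $\varphi$.

\begin{cor}\label{cor:main}
Let $G$ be a compact special group or a finitely generated Coxeter group. For every $\varphi\in\Aut(G)$, the sequences $|\varphi^n(g)|$ and $\|\varphi^n(g)\|$ have only finitely many growth rates as $g$ varies in $G$, and each is of the form $n^p\lambda^n$ with $p\in\N$ and $\lambda$ a weak Perron number.
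\end{cor}

In particular, Items (1), (3), (5), (6) and (7) of \cite[Question~2.7]{Fio26} have positive answers for these groups. For a general undistorted subgroup we make no claim about conjugacy length, unless it is comparable to stable length.

Word length in a right-angled Artin group is a sum of displacements in finitely many trees, and we treat one such tree $T$ at a time. The difficulty is that $\varphi$ need not preserve any feature of $T$. Three ingredients make up for this.
\begin{enumerate}
\item Translation lengths in $T$ are read off degrees of polynomials. A $p$--adic argument then shows that, up to finite index, $\varphi^n(g)$ is elliptic either for all $n$ or for only finitely many. We call elements of the first kind \emph{inert} (Section~\ref{sect:growth}).
\item We do not compute growth in $T$. Instead we cone off the inert subgroups. This gives a length function that lies between displacement in $T$ and word length, and for which $\varphi$ is bi-Lipschitz. We compute its growth exactly, and then sum over the trees.
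\item A dimension count in cohomology gives accessibility for the relevant splittings, although their edge groups can be infinitely generated (Section~\ref{sect:gog}). Modulo inert subgroups, $G$ then decomposes like a toral relatively hyperbolic group. There is an analogue of the Grushko decomposition (Section~\ref{sect:inert}) and one of the JSJ decomposition (Sections~\ref{sect:oneended} and~\ref{sect:invariant}).
\end{enumerate}

Several ideas are borrowed. The $p$--adic argument is the Skolem--Mahler--Lech method, as used by Bell \cite{Bell}, and the link between degrees and trees is in the spirit of \cite{MS}. From \cite{CHHL} we take the overall plan and the idea of carrying the ``palangres'' $s^nt^{-n}$ of the mapping torus through the induction. The count of turns in Section~\ref{sect:inert} follows \cite[Proposition~5.2]{Fio26}, and the invariant rays there are modelled on those of \cite{BFH}. Our surface vertices are built with the core of Fujiwara and Papasoglu \cite{FP}, along the lines of \cite[Section~6]{GL17}. Accessibility and JSJ decompositions over centralisers were obtained for compact special groups in \cite{Fio25}; we do not use those results.

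\section{Growth rates}\label{sect:growth}

\subsection{General properties}

We also use $\preceq$ and $\sim$ for functions on a group. Finite sums of PolExp sequences are PolExp. For $\lambda,\mu\geq1$ we have
\begin{equation}\label{eq:conv}
\sum_{j=1}^n\mu^{n-j}j^p\lambda^j\ \sim\ \mu^n,\quad n^p\lambda^n \quad\text{or}\quad n^{p+1}\lambda^n,
\end{equation}
according to whether $\mu>\lambda$, $\mu<\lambda$ or $\mu=\lambda$.

A \emph{weak Perron number} is a real algebraic integer $\lambda\geq1$ all of whose conjugates have modulus at most $\lambda$. This class is closed under positive real roots. If $\psi\in\mathrm{GL}_d(\Z)$ and $0\neq a\in\Z^d$, the Jordan form shows that the norms of $\psi^n(a)$ and $\sum_{j<n}\psi^j(a)$ are PolExp, with finitely many rates as $a$ varies. Here $\lambda$ is the spectral radius of $\psi$ on the sublattice spanned by the orbit of $a$. It is weak Perron, because $\lambda^2$ is an eigenvalue of maximal modulus on the tensor square of this sublattice.

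\subsection{Trees and representations}

Let $A=A_\Gamma$ be a right-angled Artin group. Its \emph{parabolic} subgroups are the conjugates of the subgroups $A_\Delta$ with $\Delta\sq\Gamma$. They are root-closed, their intersections are parabolic, and each is a direct factor of its normaliser \cite[Section~3]{AM}.

Fix a vertex $v\in\Gamma$. Let $T$ be the Bass--Serre tree of $A$, viewed as an HNN extension of $A_{\Gamma\setminus v}$ over $A_{\lk(v)}$. We write $\|a\|_T$ for translation length and $|a|_T$ for the displacement of the base vertex. The latter counts the letters $v^{\pm1}$ in a reduced word for $a$.

\begin{lem}\label{lem:raag}
The following hold.
\begin{enumerate}
\item There is a representation $W$ of $A$ by integer matrices in which each parabolic subgroup, and each centraliser of an element, is the stabiliser of a vector.
\item The stabiliser of the axis of a hyperbolic element acts on it by translations, and it is the centraliser of an element.
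\item There is a constant $N$ with the following property. If $a\in A$ is hyperbolic, an element fixing a segment of length $N\|a\|_T$ of its axis fixes the whole axis. If $a$ and $b$ have distinct axes, these overlap in length at most $N(\|a\|_T+\|b\|_T)$.
\item There is a representation $\rho$ of $A$ over $\Z[X]$ with $\deg\operatorname{tr}\rho(a)=2\|a\|_T$ for all $a\in A$, where all constants have degree $0$.
\end{enumerate}
\end{lem}
\begin{proof}
Replace each vertex $u\in\Gamma$ by two non-commuting involutions $u_1,u_2$. Then $u\mapsto u_1u_2$ embeds $A$ in a right-angled Coxeter group. Let $\sigma$ be the Tits representation of the latter, which is faithful and integral \cite{Davis}.

(1) Let $r_\Delta\colon A\to A_\Delta$ be the retraction, and let $A$ act on matrices by $a\cdot m=\sigma(a)\,m\,\sigma(r_\Delta a)^{-1}$. The identity matrix has stabiliser $A_\Delta$. For $\Delta=\Gamma$, the stabiliser of $\sigma(b)$ is the centraliser of $b$. Take the direct sum over all $\Delta$.

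(2) The pointwise stabiliser $P$ of the axis is parabolic. It is root-closed, so there are no reflections. The stabiliser of the axis contains and normalises $P$, so it equals $P\x\langle b\rangle$ with $b$ hyperbolic. This is the centraliser of $b$.

(3) Let $x$ be a vertex on the axis $L$ of $a$, and let $P_j$ be the pointwise stabiliser of $[x,a^jx]$. Then $P_{j+1}=P_j\cap aP_ja^{-1}$. By (1), a proper inclusion of parabolics changes the dimension of the fixed subspace. So $P_j=P_{j+1}=aP_ja^{-1}$ for some $j\leq\dim W$, and this group fixes $L$. If the axis of $b$ has a long overlap with $L$, it follows that $aba^{-1}b^{-1}$ fixes $L$. Then $bab^{-1}$ has axis $L$, and $bL=L$.

(4) Let $e_1,e_2$ be the simple roots of $v_1,v_2$. Let $\alpha_i$ be the linear form equal to $1$ on the simple roots of the generators not commuting with $v_i$, and to $0$ on the others. Set $\rho=\sigma$ on $A_{\Gamma\setminus v}$ and
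\[ \rho(v):=(1+Xe_1\alpha_1)(1+Xe_2\alpha_2). \]
This defines a representation, since $A_{\lk(v)}$ fixes the $e_i$ and the $\alpha_i$. The leading terms of $\rho(v)$ and $\rho(v^{-1})$ are $X^2e_1\alpha_2$ and $X^2e_2\alpha_1$.

For $b\in A_{\Gamma\setminus v}$ we have $be_i=e_i+w$, where $w$ is a non-negative combination of simple roots other than $e_1,e_2$. Thus $\alpha_j(be_i)>0$ for $j\neq i$. If $\alpha_i(be_i)=0$, then $v_ibe_i=-e_i+w$ is a root, so $w=0$. In this case $b$ commutes with $v_i$ and lies in $A_{\lk(v)}$. Now, a hyperbolic element is conjugate to a cyclically reduced word $v^{\epsilon_1}b_1\cdots v^{\epsilon_m}b_m$, where $m$ is its translation length. The coefficient of $X^{2m}$ in its trace is a product of terms $\alpha_j(b_ke_i)$, all of which we have shown to be positive. Elliptic elements have constant trace.
\end{proof}

\subsection{Inert and small subgroups}

From now on, $G\leq A$ is any finitely generated subgroup and $\varphi\in\Aut(G)$. Let $\mathfrak m$ be the ideal $(3,X)$ of $\Z[X]$. Passing to a characteristic finite-index subgroup and to a power, we assume:
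\begin{equation}\label{eq:standing}
\text{$G$ acts trivially modulo $\mathfrak m$ in $W$ and $\rho$, and $\varphi$ acts trivially on $H_1(G,\Z/3\Z)$.}
\end{equation}
For $g\in G$, the coefficient of a given power of $X$ in a given entry of the matrix of $\varphi^n(g)$, in $W$ or in $\rho$, is a function of $n\in\N$. Let $\mc F$ be the ring generated by all these functions.

\begin{lem}\label{lem:sml}
A non-zero element of $\mc F$ has only finitely many zeros.
\end{lem}
\begin{proof}
Let $I$ be the kernel of the augmentation $\Z G\to\Z/3\Z$. By \eqref{eq:standing}, $\varphi$ acts trivially on $I/I^2$, hence on each $I^k/I^{k+1}$. So $(\varphi-1)^kg\in I^k$, and the matrix of this element has entries in $\mathfrak m^k$. We have $\varphi^n(g)=\sum_k\binom nk(\varphi-1)^kg$. The coefficient of $X^j$ in any entry is therefore $\sum_ka_k\binom nk$, where $a_k$ has $3$--adic valuation at least $k-j$. The valuation of $k!$ is at most $k/2$, so this is a power series in $n$ converging on $\Z_3$. The same then holds for all elements of $\mc F$, and we conclude by Strassman's theorem.
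\end{proof}

By Lemma~\ref{lem:raag}(4), each sequence $\|\varphi^n(g)\|_T$, $n\geq0$, therefore converges to its supremum in $\N\cup\{\infty\}$.

\begin{defn}
An element $g\in G$ is \emph{inert} if this limit is $0$, and \emph{active} otherwise. A subgroup $H\leq G$ is \emph{inert} if all its elements are, and \emph{active} otherwise. It is \emph{small} if $[H,H]$ is inert. It is \emph{non-growing} if the limit is finite for all $g\in H$.
\end{defn}

Fix a non-principal ultrafilter $\om$ on $\N$. Let $A_\om$, $T_\om$, $W_\om$ be the ultrapowers of $A$, $T$, $W\otimes\Q$. Distances in $T_\om$ lie in $\Z_\om$, and the usual facts about finitely many isometries of a tree hold there. We map $G$ to $A_\om$ by $g\mapsto(\varphi^n(g))_n$. An element of $G$ is inert exactly when it is elliptic in $T_\om$.

For $H\leq G$, let $c(H)$ be the dimension over $\Q_\om$ of the fixed subspace $W_\om^H$. Some finitely generated subgroup of $H$ has the same fixed subspace. Applying Lemma~\ref{lem:sml} to minors, we see that $c(\varphi(H))=c(H)$. If $H\leq V\leq G$, the \emph{closure} of $H$ in $V$ is the subgroup of $V$ fixing $W_\om^H$ pointwise, and $H$ is \emph{closed} if it equals its closure. Intersections of closed subgroups are closed. All these notions are preserved by $\varphi$ and by conjugation.

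\begin{lem}\label{lem:small}
Let $V\leq G$.
\begin{enumerate}
\item An inert subgroup $H\leq V$ fixes a vertex of $T_\om$, and it has the same fixed set as one of its finitely generated subgroups. Its closure is inert, and $\varphi^n(H)$ fixes a vertex of $T$ for each $n\geq0$.
\item Each active $g\in V$ lies in a unique maximal small subgroup $E\leq V$, namely the stabiliser of its axis in $T_\om$. This is closed, root-closed and self-normalising. Its inert elements form a closed, root-closed, normal subgroup $K(E)$.
\item For large $n$, the group $\varphi^n(E)$ translates along a line of $T$, which gives a homomorphism $\tau_n\colon E/K(E)\to\Z$. Each non-trivial element is killed by only finitely many $\tau_n$. The group $E/K(E)$ is free abelian, of rank bounded independently of $V$ and $E$.
\end{enumerate}
\end{lem}
\begin{proof}
Part (1) follows from Serre's lemma for finitely generated subgroups, since vertex stabilisers are stabilisers of vectors.

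If $H$ is small and contains $g$, the fixed subtree of $[H,H]$ is $g$--invariant, so it contains the axis of $g$. All $H$--conjugates of $g$ then have the same axis, and $H$ preserves it. Part (2) now follows from Lemma~\ref{lem:raag}, with $K(E)$ the pointwise stabiliser of the axis.

The same argument applies in $T$ whenever $\varphi^n(g)$ is hyperbolic. This gives the $\tau_n$, and active elements are hyperbolic for all large $n$. The representation $\rho$ induces a representation of $G\leq A_\om$ over the ultrapower of $\Q(X)$, which has a degree valuation with values in $\Z_\om$. The matrix entries lie in a finitely generated subfield, and elements with $\Q$--linearly independent degrees are algebraically independent. So the translation lengths of $G$ in $T_\om$ generate a group of finite rank, in which $E/K(E)$ embeds. Finally, an abelian group of finite rank whose elements are separated by homomorphisms to $\Z$ is free.
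\end{proof}

We call $E$ a \emph{line group} of $V$. For any small subgroup $C$, we write $K(C)$ for its subgroup of inert elements. The \emph{rank} of $C$ is that of $C/K(C)$.

\subsection{Relative lengths}

A subgroup $V\leq G$ has \emph{finite type} if it is generated by finitely many elements and finitely many inert subgroups. Small subgroups have finite type. A symmetric subadditive function $V\to\R_{\geq0}$ is an \emph{admissible length} if it is bounded on each inert subgroup. Examples are the functions $|\varphi^i(\cdot)|_T$ with $i\geq0$.

A \emph{relative length} $\ell$ on $V$ is the word length for a generating set as above, provided that it is admissible. If $V$ has finite type, one exists as soon as finitely many inert subgroups contain conjugates of all the others. A relative length dominates every admissible length. So it is unique up to bi-Lipschitz equivalence, and elements of $G\rtimes_\varphi\Z$ normalising $V$ act on $(V,\ell)$ by bi-Lipschitz maps. We write $\ell_\infty$ for the associated stable length. By Lemma~\ref{lem:small}(3), the restrictions of $\ell$ and $\ell_\infty$ to a line group $E$ are equivalent to a norm on $E/K(E)$.

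The image in $\Z$ of an element of $G\rtimes_\varphi\Z$ is its \emph{height}. Throughout, $M$ denotes a subgroup of $G\rtimes_\varphi\Z$ not contained in $G$, and we write $V=M\cap G$.

\begin{defn}
The group $M$ is \emph{good} if $V$ has a relative length $\ell$ and there is a finite set $\Lambda$ of pairs $(p,\lambda)$, with $\lambda$ weak Perron, such that the following holds. For all $g\in V$ and all $s,t\in M$ of the same height $k>0$, each of the sequences
\[ \ell(s^nt^{-n}), \qquad\qquad \ell_\infty(s^ngs^{-n}) \]
is equivalent to $n^p\lambda^{kn}$ for some $(p,\lambda)\in\Lambda$.
\end{defn}

\begin{rmk}\label{rmk:powers}
Since $s^{n+1}t^{-n-1}=s(s^nt^{-n})s^{-1}\cdot st^{-1}$, both sequences satisfy $a_{n+1}\sim a_n$. So we can always replace $s,t$ with powers, and $M$ with a finite-index subgroup containing $V$.
\end{rmk}

\begin{rmk}\label{rmk:degenerate}
Say that $(s,t)$ is \emph{degenerate} if $H=\langle s,t\rangle\cap V$ is small. The image of $s^nt^{-n}$ in $H/K(H)$ is then $\sum_{j<n}\psi^j(st^{-1})$, where $\psi$ is conjugation by $s$. Thus $\ell(s^nt^{-n})$ is PolExp. Its rate is $1$ or $n$ if $H$ has rank at most $1$. Otherwise, the pair $(p,\lambda)$ lies in a finite set determined by the conjugacy class of the line group containing $H$. In particular, $M$ is good when $V$ is small.
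\end{rmk}

The rest of the article proves the following, which needs no assumption on distortion.

\begin{thm}\label{thm:good}
The group $G\rtimes_\varphi\Z$ is good.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{thm:main} and Corollary~\ref{cor:main}]
Choose a characteristic finite-index subgroup $G_0\leq G$ that is undistorted in some $A_\Gamma$, and a power $\varphi^k$, so that \eqref{eq:standing} holds for every vertex $v\in\Gamma$. Let $T_v$ be the corresponding tree, and $\ell_v$ the relative length on $G_0$ given by Theorem~\ref{thm:good}. On $G_0$ we have
\[ |\cdot|\ \preceq\ \sum_v|\cdot|_{T_v}\ \preceq\ \sum_v\ell_v\ \preceq\ |\cdot| , \]
and likewise for stable lengths. Every element of $G\rtimes_\varphi\Z$ has a power in $G_0\rtimes k\Z$. By the argument of Remark~\ref{rmk:powers}, the sequences $|s^nt^{-n}|$ and $|s^ngs^{-n}|_\infty$ therefore have the required form for all $g\in G$ and all $s,t$ of height $1$. If $s$ is the stable letter and $t=gsg^{-1}$, then $s^nt^{-n}=\varphi^n(g)g^{-1}$. This proves the theorem.

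Compact special groups are undistorted in right-angled Artin groups \cite{HW08}. A finitely generated Coxeter group has a finite-index subgroup whose action on the Niblo--Reeves complex has a special quotient with finitely many hyperplanes \cite{HW10}. This complex then embeds convexly in the universal cover of a finite Salvetti complex. Word length in a Coxeter group counts walls, so the subgroup is undistorted. Finally, both kinds of groups act geometrically on CAT(0) spaces \cite{Davis}, and so $\|\cdot\|\sim|\cdot|_\infty$.
\end{proof}

\section{Graphs of groups}\label{sect:gog}

Let $V\leq G$ have finite type. By a \emph{$V$--tree} we mean a simplicial tree with a cocompact $V$--action without inversions, in which {\bf edge groups are small and all inert subgroups are elliptic}. It is a \emph{splitting} if it is minimal and not a point. We write $V_x$ and $V_e$ for stabilisers. Vertex groups have finite type by \cite[Lemma~1.12]{Gui}. A vertex is \emph{big} if its stabiliser is not small.

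Suppose that the edge groups of $S$ are elliptic in $S'$. We write $S\vee S'$ for a tree obtained from $S$ by blowing up each vertex $x$ with $V_x$ not elliptic in $S'$ into the $V_x$--minimal subtree of $S'$. Its new edge groups have the form $V_x\cap V_{e'}$, and its elliptic subgroups are those elliptic in both trees. If there is nothing to blow up, then $S$ \emph{dominates} $S'$. In this case, if $S'$ is minimal, each of its edge groups contains an edge group of $S$.

A small subgroup $C\leq V$ is \emph{regular} if $K(C)$ is closed. It is \emph{saturated} if $K(E)\lneq C\leq E$ for a line group $E$, with $E/C$ torsion-free. Saturated subgroups are regular and root-closed.

\begin{lem}\label{lem:intersect}
Let $x$ be a vertex of a $V$--tree $S$.
\begin{enumerate}
\item If $C$ and all edge groups of $S$ are regular, then so is $C\cap V_x$.
\item If $C$ and all edge groups of $S$ are saturated, then $C\cap V_x$ is inert or saturated.
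\item Two elliptic elements of a line group $E$ have a common fixed point. If $E$ is not elliptic, it translates along a line fixed pointwise by $K(E)$.
\end{enumerate}
\end{lem}
\begin{proof}
(1) The group $K(C)\cap V_x$ equals $K(C)$ or $K(C)\cap K(V_e)$, where $e$ is the first edge from $x$ towards $\Fix(K(C))$.

(2) Let $g\in C\cap V_x$ be active, with line group $E$. Let $H$ be either $K(E)$ or the group generated by a root of $g$. Then $\Fix(H)$ is non-empty and $g$--invariant. If it missed $x$, then $g$ would fix the first edge $e$ from $x$ towards it. Since $V_e$ is saturated, we would get $H\leq V_e$, which is absurd.

(3) The group $E$ acts on $\Fix(K(E))$ through a finitely generated abelian group.
\end{proof}

The next argument is in the spirit of Dunwoody's cohomological approach to accessibility \cite{Dun}, but with finite-dimensional coefficients.

\begin{prop}\label{prop:acc}
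Consider either the splittings of $V$ with closed inert edge groups, or those with saturated edge groups. In neither class is there an infinite sequence in which each term is obtained from the previous one by blowing up vertices into splittings of their stabilisers.
\end{prop}
\begin{proof}
Each blow-up makes some element hyperbolic, so it creates a new one-edge collapse. It suffices to bound the number of distinct one-edge collapses of a splitting $S$ in the class. Call a vertex of $S/V$ \emph{redundant} if it has valence $2$ and its group equals both incident edge groups. We bound the Betti number of $S/V$ and the number of non-redundant vertices.

Let $V$ be generated by $a$ elements and $b$ inert subgroups. The Betti number is at most $a$. Consider the Mayer--Vietoris sequence, with sums over $S/V$:
\[ \bigoplus_xW_\om^{V_x}\longrightarrow\bigoplus_eW_\om^{V_e}\longrightarrow H^1(V,W_\om)\longrightarrow\bigoplus_xH^1(V_x,W_\om). \]
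Classes in the kernel of the last map vanish on inert subgroups, so this kernel has dimension at most $(a+b)\dim W$. Choose a rooted spanning tree of $S/V$, and let $e(x)$ be the edge from $x$ towards the root. Summing over the vertices other than the root, we get
\[ \sum_x\big(c(V_{e(x)})-c(V_x)\big)\leq(a+b+1)\dim W .\]
So $V_x$ lies in the closure of $V_{e(x)}$, with boundedly many exceptions.

Let $x$ be a non-exceptional leaf, with edge $e$. By minimality $V_x\neq V_e$, so we are in the saturated case. Then $V_x$ lies in the line group of $V_e$, and $V_x/V_e$ is free abelian and non-trivial. Such leaves give independent homomorphisms $V\to\Z$ vanishing on inert subgroups, so there are at most $a$ of them. Hence $S/V$ is a union of boundedly many arcs whose interior vertices have valence $2$.

For each arc, choose the spanning tree to run along it, and place the root at either end. We find that all but boundedly many vertex groups lie in the closures of both incident edge groups. In the inert case, these vertices are redundant. In the saturated case, a run of such vertices lifts to a path in $S$ whose stabilisers lie in one line group. By Lemma~\ref{lem:intersect}(3), the groups along this path cannot strictly decrease and later strictly increase. Proper inclusions of saturated groups increase the rank, which is bounded. So the run contains boundedly many non-redundant vertices.
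\end{proof}

We will use trees of cylinders \cite{GL11} in the following form.

\begin{lem}\label{lem:cyl}
Suppose that $V$ is not small, and let $S$ be a splitting with active edge groups. There is a bipartite splitting $S_c$ whose vertices are the big vertices $x$ of $S$ and the line groups $E$ containing an edge group of $S$, with an edge whenever $V_x\cap E$ is active. Line groups of rank $\geq2$ are elliptic in $S_c$. The tree $S_c$ depends only on the family of big vertex groups of $S$.
\end{lem}
\begin{proof}
By Lemma~\ref{lem:intersect}(3), the edges whose stabiliser lies in $E$ form a subtree, the \emph{cylinder} of $E$. If it is non-empty, it contains $x$ exactly when $V_x\cap E$ is active. Distinct cylinders meet only at big vertices, so $S_c$ is a tree. Each big vertex lies in at least two cylinders, as line groups are self-normalising. Each cylinder contains at least two big vertices, as $S$ is minimal. So $S_c$ is minimal, and the line groups that occur are those with active intersection with two big vertex groups. Finally, if $E$ has rank $\geq2$ and is not elliptic in $S$, an active element of $E$ fixes a line, so $E$ has a cylinder.
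\end{proof}

Let $S$ be a $V$--tree. Suppose that each vertex group carries an admissible length $\ell_x$ that is bounded on each incident edge group; we choose these on orbit representatives and transport them by conjugation. For a representative $x$, let $e_i$ represent the $V_x$--orbits of edges at $x$, and define the \emph{angle}
\[ \angle(e,e'):=\sup\{\ell_x(g^{-1}g')\mid g,g'\in V_x,\ e=ge_i,\ e'=g'e_j\} .\]
Extend this $V$--invariantly. For fixed edges $e,e'$ at any vertex $x$, we have $\angle(e,ge')=\ell_x(g)+O(1)$ for $g\in V_x$. The \emph{weight} $w(\g)$ of a segment $\g\sq S$ is its length plus the sum of the angles at its interior vertices. We write $[e,e']$ for the segment between the midpoints of two edges.

\begin{lem}\label{lem:weight}
The function $g\mapsto w[e,ge]$ is an admissible length on $V$, at bounded distance from $g\mapsto w[e,ge']$. If the edge groups are inert and the $\ell_x$ are relative lengths, then it is equivalent to a relative length on $V$.
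\end{lem}
\begin{proof}
Angles satisfy the triangle inequality, so weights do too. An inert subgroup fixes a vertex $x$ and is bounded for $\ell_x$. This gives the first assertion. For the second, generate $V$ by stable letters and the generating sets defining the $\ell_x$. The normal form of $g$ in the graph of groups is then a word of length $\preceq w[e,ge]$.
\end{proof}

\section{Splittings over inert subgroups}\label{sect:inert}

In this section, $V=M\cap G$ has finite type. Splittings over inert subgroups play the role of free splittings.

\begin{defn}
A splitting $S$ of $V$ with inert edge groups is \emph{adapted} if there are an element $s_0\in M$ of positive height that permutes the elliptic subgroups, and a map $f\colon S\to S$ with $f(gx)=s_0gs_0^{-1}f(x)$, such that one of the following holds:
\begin{enumerate}
\item[(I)] $f$ is a simplicial automorphism;
\item[(II)] the edge groups are the conjugates of one closed subgroup, and $f$ is a train track map whose transition matrix is primitive with Perron--Frobenius eigenvalue $>1$.
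\end{enumerate}
\end{defn}

Here a train track map sends vertices to vertices, and its iterates are injective on edges \cite{BH}. In both cases $f$ is a quasi-isometry, since $s_0$ permutes the elliptic subgroups.

\begin{lem}\label{lem:adapted}
If $V$ splits over a closed inert subgroup, it has an adapted splitting with closed edge groups.
\end{lem}
\begin{proof}
Among the closed inert subgroups over which $V$ splits, let $\mc Z$ consist of those with maximal $c(\cdot)$. This family is $M$--invariant. If $S,S'$ are splittings over members of $\mc Z$, the new edge groups of $S\vee S'$ are closed by Lemma~\ref{lem:intersect}(1), so they are edge groups of $S'$. By Proposition~\ref{prop:acc}, for each non-empty $V$--invariant subfamily of $\mc Z$, some splitting over it dominates all the others. Applied to $\mc Z$, this shows that $\mc Z$ consists of finitely many conjugacy classes. So we can assume that $M$ preserves the class of some $Z\in\mc Z$. Let $S_0$ dominate among splittings over conjugates of $Z$. Then $M$ permutes the elliptic subgroups of $S_0$.

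Call a vertex of $S_0$ \emph{marked} if its stabiliser is not conjugate to $Z$. These stabilisers are the maximal elliptic subgroups fixing no edge, so $M$ permutes the marked vertices. The translates of $Y:=\Fix(Z)$ cover $S_0$ and meet only at marked vertices. Thus $M$ acts on the incidence tree of marked vertices and translates of $Y$. Let $N$ be the normaliser of $Z$ in $V$. The edge $(x,Y)$ of this tree has stabiliser $N_x$.

Suppose that $N_x=Z$ for some marked $x\in Y$. Then $x$ lies in a second translate of $Y$, so the edge $(x,Y)$ lies in the minimal subtree. Collapsing the edges outside its $M$--orbit gives a splitting of type (I).

Otherwise, $Y$ is a cocompact free splitting of $N/Z$, whose vertices with non-trivial stabiliser are the marked ones. Choose $s_0\in M$ of positive height normalising $Z$. Pass to a power and enlarge the factor system $\{N_x/Z\}$ to a maximal proper invariant one, as in \cite[Lemma~5.1]{Fio26}. Then $s_0$ is represented on a free splitting $Y'$ of $N/Z$ with this factor system, either by a simplicial automorphism (if $N/Z\cong\Z$ or the system is sporadic) or by a train track map as in (II); see \cite{FM} and \cite[Theorem~A]{Lyman}.

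Form $S$ from $S_0$ by replacing the translates of $Y$ with translates of $Y'$, attaching each marked $x\in Y$ at the unique fixed point of $N_x$ in $Y'$. Maps of $Y'$ representing $s_0^{\pm1}$ respect these attaching points, so they extend to $S$. Hence $S$ is adapted.
\end{proof}

If $V_x$ is an active vertex group of an adapted splitting, let $M_x$ be its normaliser in $M$. Then $M_x\cap G=V_x$, since $V_x$ fixes only $x$. Also $M_x\not\leq G$, since $s_0$ permutes the finitely many conjugacy classes of such groups.

\begin{prop}\label{prop:inert}
Let $S$ be an adapted splitting of $V$. If $M_x$ is good for each active vertex group $V_x$, then $M$ is good.
\end{prop}
\begin{proof}
By Lemma~\ref{lem:weight}, $V$ has a relative length $\ell$, computed by weights in $S$. For $u=gs_0^j$ with $g\in V$ and $j>0$, set $f_u:=gf^j$. If $u,u'$ have the same height, then $f_u^n=u^nu'^{-n}f_{u'}^n$. By Remark~\ref{rmk:powers}, it suffices to consider $s,t\in Vs_0^j$, and from now on we write $f$ for $f_s$. All the rates below come from those of the vertex groups and the Perron--Frobenius eigenvalue, by taking sums and applying \eqref{eq:conv} at most twice. So we only need to show that they are PolExp.

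We begin with preliminaries for case (II). Metrise $S$ so that $f$ stretches each edge by $\lambda>1$. A \emph{turn} is a pair of distinct edges at a vertex. It is \emph{illegal} if some iterate of $Df$ identifies the two, where $Df(e)$ is the first edge of $f(e)$. Illegal turns cut a segment $\g$ into \emph{legal pieces}. We write $f_\#\g$ for the tightened image of $\g$. By bounded cancellation there is a constant $\kappa$ such that, in a legal piece, the points at distance more than $\kappa$ from both ends are never cancelled under iteration.

The number of illegal turns in $f^n_\#\g$ does not increase, and we call $\g$ \emph{stable} if it is constant. In this case, each legal piece of $f_\#\g$ is obtained by trimming the image of the corresponding piece of $\g$. The same applies to the axis of an element of $V$, where we count turns and weight per period.

The stabiliser of each edge of $f(e)$ contains $sV_es^{-1}$, and so equals it, as both are closed with the same value of $c$. Thus $Df^j$ never identifies two edges at $x$ in the same $V_x$--orbit, and there are finitely many orbits of illegal turns. Call a turn \emph{$j$--young} if it is illegal or lies in $f^j(e)$ for an edge $e$. For fixed $j$, these turns form finitely many orbits, and the two edges of each have the same stabiliser. So their angles are bounded, and each edge lies in boundedly many of them.

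\smallskip
{\bf Claim 1.} \emph{For each legal turn $\theta$, the sequence $\angle(Df^n\theta)$ is PolExp. If $f$ fixes a vertex and $e,e'$ are edges at it, then $\angle(e',Df^ne)$ is PolExp.}

\smallskip
The map $f$ distorts angles by bounded multiplicative and additive amounts, so we can restrict $n$ to an arithmetic progression. There are finitely many orbits of oriented edges. So, after replacing $e$ by an image and $s$ by a power, we have $Df_u(e)=e$ for some $u$ of the same height as $s$. Then $Df^n(e)=s^nu^{-n}e$. Up to bounded error, the two sequences are therefore $\ell_x(u^nu'^{-n})$ and $\ell_x(s^nu^{-n})$, for elements whose maps fix a vertex $x$. These are PolExp if $V_x$ is active, and bounded if it is inert.

\smallskip
{\bf Claim 2.} \emph{In case (II), for each $R$ there is $j_0$ with the following property. If $\g$ is stable and the legal pieces of all $f^n_\#\g$ have length $\leq R$, then each legal turn of $\g$ is cancelled within $j_0$ steps or never.}

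\smallskip
Suppose that the turn at the vertex $x$ disappears at step $j$. Then $f^j(x)=f^j(y)$ for a point $y$ in an adjacent legal piece. For $i<j$, the segment $\sigma_i=[f^ix,f^iy]$ consists of two legal legs of equal length, meeting at an illegal turn. This length is a distance between vertices, so it lies in a finite set depending on $R$. Hence each interior vertex of $\sigma_i$ is at a definite distance from the endpoint of its leg. That distance is multiplied by $\lambda$ at each step, so legal turns of $\sigma_i$ survive fewer than $j_1$ steps, where $j_1$ depends only on $R$. For $i\geq j_1$, all turns of $\sigma_i$ are therefore $j_1$--young, and $\sigma_i$ lies in one of boundedly many $V$--orbits. These orbits are distinct for distinct $i$, since $\sigma_i$ takes exactly $j-i$ steps to become a point. This bounds $j$.

\smallskip
{\bf Claim 3.} \emph{For each segment or axis $\g$, the sequence $w(f^n_\#\g)$ is PolExp.}

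\smallskip
In case (I) this is Claim~1, so assume (II). Passing to a power, each $f(e)$ meets every orbit of edges. Let $a_m$ be the sum of the angles $\angle(Df^m\theta)$, over representatives $\theta$ of the turns in the paths $f(e)$. The turns of $f^n(e)$ are the $Df^m\theta$ with $\theta$ in the image of an edge of $f^{n-m-1}(e)$. Hence
\[ w(f^n(e))\sim\lambda^n+\sum_{m<n}\lambda^{n-m}a_m=:b_n , \]
which is PolExp and independent of $e$.

We can assume that $\g$ is stable. For large $n$, each turn of $f^n_\#\g$ is illegal, or lies in $f^n(e)$ for an edge $e$ meeting $\g$, or is the image of a legal turn $\theta$ of $\g$ that is never cancelled. If the lengths are unbounded, some iterate of $\g$ contains an edge that is never cancelled. Then $w(f^n_\#\g)\sim b_n+\sum_\theta\angle(Df^n\theta)$. If the lengths are bounded, Claim~2 shows that, for $n\geq j_0$, each turn of $f^n_\#\g$ is $j_0$--young or is never cancelled. The number of turns of the second kind is eventually constant. In both cases we conclude by Claim~1.

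\smallskip
Claim~3 deals with $\ell_\infty(s^ngs^{-n})$ for hyperbolic $g$. For elliptic $g$, this is a stable length in a vertex group. We are left with $\ell(s^nt^{-n})$.

A \emph{thread} is a sequence $x=(x_n)$ of points of $S$, defined for large $n$, with $x_{n+1}=f(x_n)$. Threads that eventually agree are identified. The group $\langle V,s\rangle$ acts on threads, by $(gx)_n=s^ngs^{-n}x_n$ and $(sx)_n=x_{n+1}$. If $x\neq y$, the segments $[x_n,y_n]$ are eventually stable, so their initial germs evolve by $Df$. Thus the relation $y_n\in[x_n,z_n]$ is eventually true or eventually false. If it is true, we say that $y$ lies \emph{between} $x$ and $z$. Translating time $n$ by $t^ns^{-n}$ identifies the threads of $f_s$ with those of $f_t$, so $s$ and $t$ play symmetric roles.

\smallskip
{\bf Claim 4.} \emph{Suppose that $f$ has no periodic point. Then there is $o\in S$ such that $o,f(o),f^2(o),\dots$ lie in this order on a ray. Let $x^m$ be the thread $n\mapsto f^{n-m}(o)$, and let $X_m$ be the set of threads $z$ such that $x^m$ is not between $z$ and $x^{m+1}$. Then the decreasing sets $X_m$ have empty intersection.}

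\smallskip
In case (I), take $o$ on the axis of $f$. In case (II), the direction from a point towards its image orients the edges of $S$, with exactly one outgoing edge at each vertex. Following these edges gives a ray $\varrho\cong[0,\infty)$. For each $z\in\varrho$, the projection of $f(z)$ to $\varrho$ is larger than $z$. Let $b$ be the projection of $f(0)$. Each $z\geq b$ lies in $[f(0),f(z)]$, so it has a preimage in $[0,z)$. Successive preimages eventually enter $[0,b]$, as otherwise they would converge to a fixed point. Letting $z\to\infty$, compactness gives $o\in[0,b]$ whose whole orbit lies in $\varrho$.

Suppose that $z\in\bigcap X_m$. Then all $x^m$ lie between $x^0$ and $z$. Fix a time after which $[x^0_n,z_n]$ is stable. For all $m$ beyond some $m_0$, the threads $x^m$ end up in the same legal piece. So, at the chosen time, they are represented by points $q_m$ of one legal segment, converging monotonically to a point $q$.

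Fix $j\geq1$. For each $m\geq m_0$, the points $q_m$ and $f^j(q_{m+j})$ are identified by an iterate of $f$. So, for large $n$, the legal segments $f^n[q_{m_0},q]$ and $f^{n+j}[q_{m_0+j},q]$ have the same length and initial point, and they agree except on terminal subsegments of length $o(\lambda^n)$. Their endpoints differ, as $f$ has no periodic point. Hence $[f^nq,f^{n+j}q]$ is eventually stable, and consists of two legal pieces of the same length $\leq\kappa$. Its legal turns all get cancelled, since their distance to an endpoint is multiplied by $\lambda$ at each step. By Claim~2, all its turns are $j_0$--young for large $n$, with $j_0$ independent of $j$. Only boundedly many such segments share an initial germ. But different values of $j$ give different segments with the same initial germ, a contradiction.

\smallskip
We now finish the proof. Passing to powers, each of $f_s,f_t$ has either a fixed point or no periodic point. Let $o$ and $o'$ be fixed points, or the points given by Claim~4. Consider the threads
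\[ x^m_n:=f_s^{n-m}(o),\qquad\qquad y^m_n:=s^nt^{-n}f_t^{n-m}(o') ,\]
so that $x^m=s^{-m}x^0$ and $y^m=t^{-m}y^0$. If $f_t$ has no periodic point, define $Y_m$ like $X_m$. We first dispose of two special cases.

Suppose that both maps have fixed points and $x^0=y^0$. For large $m$, the element $g=s^mt^{-m}$ takes $o'$ to $o$, and $s^{n+m}t^{-n-m}=s^n(gtg^{-1})^{-n}g$. The maps of $s$ and $gtg^{-1}$ both fix $o$, so we are reduced to a vertex group or an inert edge group.

Suppose that neither map has a periodic point and every $X_m$ meets every $Y_{m'}$. Fix a thread $z$. For large $m,m'$, the half-trees $X_m$ and $Y_{m'}$ intersect and both miss $z$, so they are nested. By Claim~4, the two families then generate the same filter, which is therefore invariant under $H=\langle s,t\rangle\cap V$. Given finitely many $h_i\in H$, we can thus find $m$ and a thread $z'$ such that $z,h_ix^m,h_ix^{m+1},z'$ are aligned in this order for all $i$. Take the $h_i$ to be the suffixes of a product of commutators. At a large time $n$, each letter moves subsegments of $[z_n,z'_n]$ by a fixed translation, so the product fixes $[x^m_n,x^{m+1}_n]$. Edge groups are inert, so $H$ is small. Its rank is at most $1$: otherwise it would fix a unique vertex, which $f_s$ would fix too. Remark~\ref{rmk:degenerate} now applies.

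In all remaining cases, Claim~4 gives $m$ with $x^m\neq y^m$ such that, for large $n$, the segment from $o$ to $s^nt^{-n}o'$ is the concatenation of
\[ [o,f_s^{n-m}o],\qquad [x^m_n,y^m_n],\qquad s^nt^{-n}[f_t^{n-m}o',o'] .\]
The weight of the middle segment is PolExp by Claim~3; increasing $m$ by $1$ accounts for the two junctions. The first segment is either a point, or it has length $\succeq n$, because the segments $[f^jo,f^{j+1}o]$ are eventually legal or always contain an illegal turn. In the latter case its weight is equivalent to $\sum_{j\leq n}\big(1+w(f^j_\#[o,f^2o])\big)$, which is PolExp. The third segment is similar. Finally, let $e,e'$ be edges containing $o,o'$. The weight of $[e,s^nt^{-n}e']$ involves at most two further angles, at the endpoints. These are constant or covered by Claim~1.
\end{proof}

\section{One-ended groups}\label{sect:oneended}

\subsection{Surface vertices}

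In this subsection, $V=M\cap G$ has finite type, is not small, and is \emph{one-ended}, meaning that it does not split over a closed inert subgroup. By Lemma~\ref{lem:intersect}(1), if $S,S'$ have regular edge groups, the new edge groups of $S\vee S'$ are active.

A \emph{line splitting} is a splitting with active regular edge groups in which all line groups of rank $\geq2$ are elliptic. A \emph{saturated splitting} is a line splitting with saturated edge groups. An element or subgroup is \emph{universally elliptic} if it is elliptic in all saturated splittings. A line group is \emph{flexible} if it is not universally elliptic. It then has rank $1$, so it has no proper saturated subgroup. We call a small subgroup \emph{hyperbolic} in a tree if it is not elliptic.

\begin{lem}\label{lem:sym}
Let $S,S'$ be one-edge line splittings over $C,C'$. If $C$ is hyperbolic in $S'$, then $C'$ is hyperbolic in $S$.
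\end{lem}
\begin{proof}
As $C$ has rank $1$, all its active elements are hyperbolic in $S'$. If $C'$ were elliptic in $S$, the new edge groups of $S'\vee S$ would be inert, so there would be none. Then $S'$ would dominate $S$, and $C$ would contain an edge group of $S'$, a contradiction.
\end{proof}

A vertex of a $V$--tree is a \emph{surface vertex} if its stabiliser $Q$ has a closed inert normal subgroup $K$, the \emph{fibre}, such that $Q/K$ is the fundamental group of a compact hyperbolic surface, and the following holds. The \emph{peripheral subgroups} of $Q$ are the preimages of the maximal boundary subgroups, and taking stabilisers is a bijection from incident edges to peripheral subgroups. An element of $Q$ is \emph{peripheral} if it lies in $K$ or in a peripheral subgroup. Each two-sided, non-peripheral, simple closed curve on the surface is dual to a splitting of $V$.

\begin{lem}\label{lem:core}
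Let $U,S$ be line splittings such that each edge group of either is hyperbolic in the other. There is a bipartite $V$--tree $\mc R(U,S)$, whose vertices are surface vertices and \emph{point vertices}, with the following properties.
\begin{enumerate}
\item Each of $U$ and $S$ is dual to a family of disjoint two-sided simple closed curves on the surfaces.
\item Each point group is the intersection of a vertex group of $U$ and one of $S$. A subgroup is elliptic in both $U$ and $S$ exactly when it lies in a point group or a fibre.
\item A non-peripheral element of a surface group $Q$ is active. Its line group is the preimage of a maximal cyclic subgroup of $Q/K$.
\end{enumerate}
\end{lem}
\begin{proof}
For an edge $e$ of either tree, let $\Ax(e)$ be the axis of $V_e$ in the other tree. For a vertex $x\in U$, let $S_x\sq S$ be the $V_x$--minimal subtree. Consider the square complex
\[ \mc C:=\bigcup_x\{x\}\x S_x\ \cup\ \bigcup_{e\sq U}e\x\Ax(e)\ \sq\ U\x S .\]
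It is cocompact, and it is a tree of trees, so it is simply connected. A subgroup elliptic in both $U$ and $S$ fixes a vertex of $\mc C$.

Call \emph{tracks} the components of the preimages of the midpoints of edges $e'\sq S$. We view them as subtrees of $U$. They are dual to a $V$--tree, which is minimal because each track crosses an axis in some $S_x$. Suppose that a track over $e'$ has inert stabiliser. If the track meets $\Ax(e')$, this stabiliser is $K(V_{e'})$. Otherwise it is $K(V_{e'})\cap V_x$, where $x$ is the vertex of the track nearest to $\Ax(e')$. Both groups are closed, contradicting one-endedness. So every track over $e'$ has active stabiliser and contains $\Ax(e')$, and there is only one.

Thus $e\sq\Ax(e')$ implies $e'\sq\Ax(e)$. The converse holds by symmetry, so the track equals $\Ax(e')$. Hence every edge of $\mc C$ lies in exactly two squares.

Let $e\x e'$ be a square, and let $E,E'$ be the line groups of $V_e,V_{e'}$. By Lemma~\ref{lem:intersect}(3), we have $K(E)\leq K(V_{e'})\leq K(E')$, and symmetrically. So the stabiliser of the square is $K:=K(E)=K(E')$. This group is the same for all squares in one component $\Omega$ of $\mc C\setminus\mc C^{(0)}$. Let $Q$ be the stabiliser of $\Omega$. Since $K$ is root-closed, $Q/K$ is torsion-free and acts freely on the surface $\Omega$. Moreover $Q/K$ is not virtually abelian, and $Q$ is not small, since $E\neq E'$.

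Consider the bipartite graph on the components $\Omega$ and the vertices of $\mc C$, with an edge for each component of a vertex link. It is a tree, as $\mc C$ is simply connected. Components of links are lines or circles. A circle gives an edge with stabiliser $K$, which lies outside the minimal subtree by one-endedness. Each $\Omega$ lies in the minimal subtree, so this edge leads to a leaf. We delete such leaves and fill in the corresponding punctures. After truncating it near the remaining vertices, $\Omega$ becomes the universal cover of a compact hyperbolic surface with fundamental group $Q/K$. This defines $\mc R(U,S)$ and proves (1) and (2).

A non-peripheral $g\in Q$ fixes only one vertex of $\mc R(U,S)$, so it is active by (2). Let $E$ be its line group; then $K\leq K(E)$. The fixed set of $K(E)$ is $g$--invariant, so $K(E)\leq Q$. By (2), either $K(E)=K$ or $K(E)$ lies in a peripheral subgroup $B$. In the latter case, $K(E)\leq B\cap gBg^{-1}=K$. Thus $K\langle g\rangle$ is normal in $E$. It follows that $E\leq Q$ and $E/K$ is abelian, which gives (3).
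\end{proof}

By (3), the splitting dual to a two-sided curve is saturated unless the curve bounds a M\"obius band.

\begin{lem}\label{lem:partner}
Given flexible line groups $E_1,\dots,E_m$, there is a saturated splitting in which they are all hyperbolic.
\end{lem}
\begin{proof}
By induction, $E_1,\dots,E_{m-1}$ are hyperbolic in a saturated splitting $S_1$, and $E_m$ is hyperbolic in a one-edge saturated splitting $S_2$. Let $S_1'$ and $S_1''$ be the collapses of $S_1$ retaining the edges whose groups are hyperbolic, respectively elliptic, in $S_2$. If $S_1'$ is a point, take $S_1\vee S_2$.

Otherwise, Lemmas~\ref{lem:sym} and~\ref{lem:core} show that $S_1'$ and $S_2$ are dual to a multicurve $\alpha$ and a curve $\beta$ on one surface. Each component of $\alpha$ crosses $\beta$, and none bounds a M\"obius band. Twist $\beta$ many times about one curve from each isotopy class in $\alpha$. The result crosses any prescribed finite set of arcs and closed curves, each of which crosses $\alpha$ or $\beta$. So it is dual to a saturated splitting $S_3$ in which each $E_i$ hyperbolic in $S_1'$ or $S_2$ is hyperbolic. The edge groups of $S_1''$ lie in point groups, so they are elliptic in $S_3$. Take $S_1''\vee S_3$.
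\end{proof}

\begin{prop}\label{prop:surfaces}
The group $M$ acts on a bipartite $V$--tree $\mc R$, possibly a single vertex, whose vertices are surface vertices and point vertices, such that:
\begin{enumerate}
\item edge groups are universally elliptic, and non-peripheral elements of surface groups are not;
\item each point group is $V$ or an intersection of two vertex groups of saturated splittings;
\item point groups are elliptic in all saturated splittings over flexible line groups.
\end{enumerate}
\end{prop}
\begin{proof}
If there is no saturated splitting over flexible line groups, take a single point vertex. Otherwise, by Proposition~\ref{prop:acc}, choose such a splitting $U$ with no blow-up of the same kind. By Lemma~\ref{lem:partner}, its edge groups are hyperbolic in a saturated splitting $S$. By Lemma~\ref{lem:sym}, this remains true after collapsing the edges of $S$ whose groups are elliptic in $U$. So $\mc R(U,S)$ is defined. We first observe:
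\begin{equation}\label{eq:star}
\text{if an edge group $E$ of a saturated splitting is flexible, it is hyperbolic in $U$ or in $S$.}
\end{equation}
Indeed, let $S'$ be the one-edge splitting over $E$, and suppose that $E$ is elliptic in $U$. By Lemma~\ref{lem:sym} we can form $U\vee S'$. Its new edge groups are saturated, hence conjugate to $E$, so there are none. Thus $E$ contains an edge group of $U$, and it is hyperbolic in $S$.

\smallskip
{\bf Property (1).} Let $B$ be an edge group of $\mc R(U,S)$, with point group $P$. Suppose that $B$ is hyperbolic in a one-edge saturated splitting $S'$. Then $B$ is active, and it is regular since $K(B)$ is the fibre. Its edge lies in the minimal subtree. Otherwise it would lead to a leaf with $P=B$, and an essential arc with both ends on this boundary component would split $V$ over the fibre.

So the edge gives a one-edge line splitting $S_B$. By \eqref{eq:star}, $B$ is not equal to its line group $E$. Apply Lemmas~\ref{lem:sym} and~\ref{lem:core} to $S_B$ and $S'$. We find that $S_B$ is dual to a curve bounding a M\"obius band. Hence $P=E$ is a leaf of the graph of groups, with $[E:B]=2$ and $K(E)=K(B)$. We absorb all such leaves into the surfaces, by gluing in M\"obius bands. The resulting tree $\mc R$ satisfies (1) and (2).

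\smallskip
{\bf Property (3).} Suppose that a point group $P$ is not elliptic in a one-edge saturated splitting over a flexible group. Blowing up $\mc R$, we see that $V$ splits over $P\cap E$ for one of the edge groups $E$. This intersection is regular by Lemma~\ref{lem:intersect}(1) and inert by \eqref{eq:star}, contradicting one-endedness.

\smallskip
{\bf Invariance.} We first show that no edge group $B$ of $\mc R$ lies in a fibre. If it did, it would lie in the fibre $K'$ of a surface vertex adjacent to its point vertex, and $B\leq K'\lneq P$. Folding to enlarge this edge group to $K'$ would then split $V$ over $K'$. It follows that each edge group fixes exactly one point vertex.

Let $\mc R',U',S'$ be the trees obtained by twisting the actions by an element of $M$. Let $Q'$ be a surface group of $\mc R'$. Its fibre and peripheral subgroups are elliptic in $\mc R$. If $Q'$ were not, some non-peripheral simple closed curve would fix an edge of $\mc R$ \cite[Theorem~III.2.6]{MS}, contradicting (1). Also, $Q'$ contains an edge group of $U'$, so it does not lie in a point group by \eqref{eq:star}. Hence $Q'$ lies in a surface group of $\mc R$. By symmetry, the two trees have the same surface groups. By (1), they have the same fibres and peripheral subgroups.

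A point group $P$ of $\mc R$ is elliptic in $U'$ and $S'$ by (3). It contains an edge group, so it lies neither in a fibre nor in an absorbed group. Hence it lies in a point group of $\mc R'$. By symmetry, and since edge groups fix only one point vertex, the two trees have the same point groups. Vertices are determined by their stabilisers, and $P$ is adjacent to $Q$ exactly when it contains a peripheral subgroup of $Q$. So $M$ acts on $\mc R$.
\end{proof}

\subsection{Rigid vertices}

We use the following special case of \cite[Theorem~5.1]{Gui}.

\begin{thm}[Guirardel]\label{thm:rips}
Let a group $H$ act minimally and non-trivially on an $\R$--tree $Y$, and suppose that $H$ is finitely generated relative to a finite family $\mc H$ of elliptic subgroups. Assume that tripod stabilisers are trivial, and that each arc with non-trivial stabiliser has the same stabiliser as its subarcs. Then either $H$ splits over the trivial group relative to $\mc H$, or $Y$ is a graph of actions whose vertex actions are simplicial, axial, or dual to arational measured foliations on compact $2$--orbifolds.
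\end{thm}

\begin{prop}\label{prop:rigid}
Let $R\leq G$ have finite type and not be small. Let $\mc D$ be a finite family of active subgroups of $R$, each contained in a small subgroup of $G$ that is normalised by an element of non-zero height. Then either $R$ is non-growing, or it has a one-edge splitting in which the members of $\mc D$ are elliptic, over a subgroup that is closed inert or saturated in $R$.
\end{prop}
\begin{proof}
Suppose that $R$ is not non-growing. We run the Bestvina--Paulin construction with a coarser metric on $T$, chosen so that arc stabilisers are easy to describe.

\smallskip
{\bf Step 1: the limit tree.} Let $\mc L$ be the set of $G$--translates of axes of hyperbolic elements of the groups $\varphi^n(D)$, for $D\in\mc D$ and $n\geq0$. By hypothesis it consists of finitely many orbits. So its lines have uniformly bounded overlaps, by Lemma~\ref{lem:raag}(3).

For a segment $I\sq T$, let $P(I)\leq A$ be its pointwise stabiliser. For $r\geq-1$, call $I$ \emph{$r$--short} if it is an edge, or lies in a line of $\mc L$, or has $\dim W^{P(I)}\leq r$. Only edges are $(-2)$--short. Let $d_r(x,y)$ be the least number of $r$--short segments covering $[x,y]$. This is a $G$--invariant metric on vertices, additive along segments up to an error of $1$. These notions pass to $T_\om$.

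Let $R$ be generated by a finite set $F$ and inert subgroups $H_1,\dots,H_b$. By Lemma~\ref{lem:small}(1), we can assume that $F\cap H_i$ has the same fixed set in $T_\om$ as $H_i$. Write $\Min(g)\sq T_\om$ for the axis or fixed set of $g$. Choose a vertex $o$ minimising the sum of the distances to the $\Min(g)$, $g\in F$. Then each non-degenerate segment from $o$ to some $\Min(g)$ lies in the bridge from some $\Min(g')$ to $\Min(g)$, with $g'\in F$. Hence it lies in a fundamental domain of the axis of $gg'$.

Set $\mu_r:=\max_{g\in F}d_r(o,go)\in\N_\om$. For each $g\in R$, the distance $d_r(o,go)$ is at most a finite multiple of $\mu_r$. So $\mu_{-2}$ is infinite, while $\mu_{\dim W}\leq1$. Fix $r\geq-1$ with $\mu_r$ finite and $\mu_{r-1}$ infinite. The standard part of $d_{r-1}/\mu_{r-1}$ is a pseudo-metric on the convex hull of $Ro$. It is additive along segments, and its metric quotient is an $\R$--tree. By the choice of $o$, some element of $F\cup F^2$ is hyperbolic in this tree. Replacing $o$ with its projection to the axis of that element, we obtain a minimal $\R$--tree $Y$. Inert subgroups fix points of $Y$. If $r\geq0$, so do the members of $\mc D$.

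\smallskip
{\bf Step 2: a transverse covering.} Call a segment of the hull \emph{long} if its image in $Y$ is not a point. Let $I$ be long and $r$--short. Set $\widehat I:=\Fix(P(I))$ if $r\geq0$. If $r=-1$, let $\widehat I$ be the line of $\mc L_\om$ containing $I$. Every long segment $I'\sq\widehat I$ has $P(I')=P(I)$ and $\widehat{I'}=\widehat I$. For $r\geq0$, this is because $I'$ is not $(r-1)$--short. For $r=-1$, it follows from Lemma~\ref{lem:raag}(3).

Since $\mu_r$ is finite, each arc of $Y$ is covered by finitely many of the images of the subtrees $\widehat I$, and two distinct images share at most one point. So they form a transverse covering. Its skeleton is a minimal simplicial tree \cite[Lemmas~1.5 and~1.15]{Gui}. Inert subgroups and members of $\mc D$ are elliptic in it, since each fixes a point or preserves a piece.

Fix a piece $Y_0$, the image of $\widehat I$. Let $R_0$ be its stabiliser and $K:=R\cap P(I)$. Then $K$ is closed, inert and normal in $R_0$. It acts trivially on $Y_0$, and $R_0/K$ is torsion-free. Suppose that $g\in R_0$ is active and its axis contains a long segment. This axis lies in $\widehat I$, so its pointwise stabiliser is $P(I)$. Hence the line group $E$ of $g$ in $R$ satisfies
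\begin{equation}\label{eq:E}
K(E)=K \qquad\text{and}\qquad E\leq R_0 .
\end{equation}

\smallskip
{\bf Step 3: arc stabilisers.} Let $C$ be the pointwise stabiliser of an arc of $Y_0$. The arc is the image of a segment of $\widehat I$. Let $I^\circ$ be the part of this segment that maps to the interior of the arc. Then $C$ acts on $I^\circ$ by translations, with kernel $K$. In particular $C$ is small, and each $g\in C\setminus K$ is active with $I^\circ$ in its axis. It follows that tripod stabilisers equal $K$. No element flips an arc, since parabolics are root-closed.

Suppose that there is $g\in C\setminus K$. A root of $g$ moves the points of the axis less than $g$ does, so it lies in $C$. By \eqref{eq:E}, $C$ is saturated. Now let $h$ fix a subarc. Then $\langle g,h\rangle$ is small, so $h$ translates along the axis of $g$. On this axis, the function $d_{r-1}(x,hx)$ is invariant under $g^k$ for all $k\in\Z_\om$. Every point of $I^\circ$ can be moved over the subarc by some $g^k$, so $h\in C$. Thus $C$ is also the stabiliser of every subarc.

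\smallskip
{\bf Step 4: the splitting.} Suppose that $Y_0$ lies in a line, as is the case if $r=-1$. Then $R_0$ acts on it by translations, and the kernel is an arc stabiliser. So $R_0$ is small, because line groups are self-normalising. Hence $R_0\neq R$, and the kernel is an edge group of the skeleton. This gives the required splitting.

Suppose next that $Y_0$ has a proper $R_0$--invariant subtree $Y_1$. By minimality of $Y$, some point $y\in Y_0\setminus Y_1$ lies in a second piece. Each element of $R_0$ fixing $y$ fixes an arc from $y$ towards $Y_1$. By Step~3, this edge group of the skeleton is an arc stabiliser, and again we are done.

Otherwise, we apply Theorem~\ref{thm:rips} to the action of $R_0/K$ on $Y_0$. This group is finitely generated relative to finitely many elliptic subgroups, by \cite[Lemma~1.12]{Gui}. Suppose that the first alternative holds for every enlargement of this finite family. Chains of relative free factor systems are finite, so $R_0$ then splits over $K$ relative to all point stabilisers of $Y_0$.

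If not, $Y_0$ is a graph of actions. A simplicial or axial vertex action splits $R_0$ over an arc stabiliser, as $Y_0$ is not a line. An orbifold is a surface, since $R_0/K$ is torsion-free and tripod stabilisers are trivial. As it carries an arational foliation, it contains a two-sided, non-peripheral, simple closed curve not bounding a M\"obius band. This curve is hyperbolic in $Y_0$. By \eqref{eq:E}, its line group preserves the vertex action, so it is exactly the preimage of the cyclic group of the curve. Thus $R_0$ splits over this line group.

In each case, the point stabilisers of $Y_0$ are elliptic in the splitting of $R_0$. We use it to blow up the skeleton, and then collapse all other edges.
\end{proof}

\begin{lem}\label{lem:nongrowing}
Suppose that $R=M\cap G$ has finite type, is non-growing and is not small. Then $M$ acts on a simplicial tree $T_R$ on which $R$ acts cocompactly. The elliptic subgroups of $R$ are the inert ones, and axes of elements of $R$ with distinct line groups satisfy the overlap bound of Lemma~\ref{lem:raag}(3).
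\end{lem}
\begin{proof}
Choose $o\in T_\om$ as in Step~1 above. The elements of $F\cup F^2$ have finite translation length, so each element of $R$ moves $o$ by a finite distance. The hull of $Ro$ is thus a simplicial tree. Let $T_R$ be its minimal subtree. The action is irreducible, as $R$ is not small. Its length function $\lim_n\|\varphi^n(\cdot)\|_T$ is $M$--invariant. Minimal irreducible actions are determined by their length functions up to a unique equivariant isometry \cite{CM}, so the action extends to $M$.
\end{proof}

\section{Invariant graphs of groups}\label{sect:invariant}

\subsection{Growth}

Suppose that $M$ acts on a $V$--tree, and write $M_x$ for vertex stabilisers. We call a vertex $x$ \emph{pseudo-Anosov} if $V_x$ is an extension of the fundamental group of a compact hyperbolic surface by an inert subgroup $K\lhd M_x$, such that non-peripheral elements are active, each incident edge group is a peripheral subgroup, and the elements of $M_x\setminus V_x$ induce pseudo-Anosov mapping classes.

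\begin{prop}\label{prop:growth}
Let $V=M\cap G$ have finite type. Suppose that $M$ acts on a bipartite $V$--tree $J$, possibly a single vertex, with active edge groups and with all line groups of rank $\geq2$ elliptic. Suppose that the two kinds of vertices are:
\begin{enumerate}
\item \emph{line vertices}, whose stabilisers are pairwise distinct line groups;
\item big vertices, each of which is pseudo-Anosov or has non-growing stabiliser.
\end{enumerate}
Then $M$ is good.
\end{prop}
\begin{proof}
For a non-growing big vertex $x$, let $T_x$ be the tree of Lemma~\ref{lem:nongrowing}. Each vertex group has finitely many conjugacy classes of maximal inert subgroups, so $V$ has a relative length $\ell$. Small subgroups of big vertex groups have rank $\leq1$. So edge groups have rank $1$, and line groups of rank $\geq2$ are stabilisers of line vertices. By Remark~\ref{rmk:degenerate}, we can therefore disregard degenerate pairs.

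Pass to a finite-index subgroup of $M$ so that the following hold. The group $M$ acts trivially on $J/V$, and the stabiliser of each edge $e$ acts trivially on $V_e/K(V_e)$. At a line vertex with group $E$, no eigenvalue on $E/K(E)$ is a root of unity other than $1$. Finally, each edge $e$ is fixed by an element $t_e\in M$ of any given height occurring in $M$, which is elliptic in $T_x$ if the big endpoint $x$ of $e$ is non-growing. The last condition can be met because the $M$--stabiliser of $e$ preserves the axis of $V_e$ in $T_x$.

\smallskip
{\bf Step 1: vertex groups.} We define admissible lengths $\ell_x$ that are bounded on incident edge groups. By Lemma~\ref{lem:weight}, we have $\ell_x\preceq\ell$ on $V_x$. We compare the two on sequences $z_j=u^ju'^{-j}$, where $u,u'\in M_x$ have the same height $k>0$.

(a) At a line vertex with group $E$, let $E_0$ be generated by $K(E)$ and the incident edge groups. Let $\ell_x$ be a norm on $(E/E_0)\otimes\R$. The sequence $\ell(z_j)$ is PolExp by Remark~\ref{rmk:degenerate}. If it grows exponentially, then $\ell_x(z_j)\sim\ell(z_j)$, because $M_x$ acts trivially on $E_0/K(E)$. Otherwise, by Kronecker's theorem, the image of $z_j$ in $E/K(E)$ is a polynomial in $j$.

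(b) At a pseudo-Anosov vertex, let $\ell_x$ be displacement in the $\R$--tree dual to the invariant foliation on which $u,u'$ act as homotheties of ratio $\lambda^k>1$, their dilatation. Each of $u,u'$ has a unique fixed point in the completion. Point stabilisers in $V_x$ are $K$ or peripheral. Word length in $V_x/K$ grows at most like $\lambda^{kj}$ under conjugation by $u^j$ (see \cite{Thurston} and \cite[Section~4]{CHHL}), and summing gives $\ell(z_j)\preceq\lambda^{kj}$. Also $\ell_x(z_j)=\lambda^{kj}d(u^{-j}o,u'^{-j}o)$, where $o$ is the base point. So $\ell_x(z_j)\sim\ell(z_j)\sim\lambda^{kj}$, unless the two fixed points coincide. In that case, $(u,u')$ is degenerate, and $u,u'$ fix the same edges at $x$.

(c) At a non-growing vertex, let $\ell_x(g)$ be the least number of edges and of segments of axes of incident edge groups needed to cover $[o,go]\sq T_x$. This comes from an $M_x$--invariant metric. On $V_x$, the length $\ell$ is dominated by displacement in $T_x$. So $\ell(z_j)\preceq j$, and $\ell(z_j)$ is bounded if $u,u'$ are both elliptic in $T_x$.

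Suppose that $u$ is hyperbolic in $T_x$ and fixes no edge of $J$. Its axis has uniformly bounded overlap with the axes of the incident groups $V_e$, since otherwise those of $V_e$ and $V_{ue}$ would have a long overlap. Hence $\ell_x(z_j)\sim\ell(z_j)\sim j$, unless $u'$ is hyperbolic with the same repelling end as $u$. In that case $(u,u')$ is degenerate.

\smallskip
{\bf Step 2: a factorisation.} Let $s,t\in M$ have the same positive height. If $s$ is hyperbolic in $J$, let $\xi_s$ be its repelling end. Otherwise, let $\xi_s$ be a vertex fixed by $s$, and choose a line vertex if possible. Define $\xi_t$ likewise.

Suppose that $\xi_s=\xi_t$. If this is a vertex, Step~1 applies. If it is an end, the elliptic elements of $H=\langle s,t\rangle\cap V$ form a small normal subgroup with cyclic quotient. Then $H$ is small, as line groups are self-normalising, and $(s,t)$ is degenerate. So assume that $\xi_s\neq\xi_t$, and let $\g$ be the geodesic joining them.

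If $\xi_s$ is a vertex, let $e$ be the first edge of $\g$. Otherwise, let $e$ be an edge of $\g$ far out on the axis of $s$. Choose $e'$ similarly for $t$. Then
\[ s^nt^{-n}=(s^nt_e^{-n})\,(t_e^nt_{e'}^{-n})\,(t_{e'}^nt^{-n}) .\]
The middle term is the product of the elements $t_{e_i}^nt_{e_{i+1}}^{-n}$, over consecutive edges from $e$ to $e'$. If $\xi_s$ is a vertex, the first term lies in its stabiliser. Otherwise, set $u:=t_e$ and $t_{s^{-1}e}:=s^{-1}us$. Induction on $n$ gives
\[ s^nu^{-n}=\prod_{j=1}^n\,(u^{-1}s)\cdot t_{s^{-1}e}^{\,j}\,t_e^{-j} ,\]
and we expand each $t_{s^{-1}e}^jt_e^{-j}$ along the edges from $s^{-1}e$ to $e$. The third term is treated in the same way.

We have written $s^nt^{-n}$ as a product of \emph{factors} $z_j$ as in Step~1, separated by constant elements. Finitely many sequences $(z_j)$ occur, each either with $j=n$ only or with all $1\leq j\leq n$. The factors correspond to consecutive vertices of $s^n\g$. Indeed, if $g$ is the prefix preceding the factor $z$ associated with $e_i,e_{i+1}$, then $ge_i$ and $gze_{i+1}$ are consecutive edges of $s^n\g$. Lemma~\ref{lem:weight} and the triangle inequality give
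\begin{equation}\label{eq:sandwich}
\sum_z\big(1+\ell_x(z)\big)\ \preceq\ \ell(s^nt^{-n})\ \preceq\ \sum_z\big(1+\ell(z)\big),
\end{equation}
with sums over the factors. The right-hand side is PolExp by Step~1 and \eqref{eq:conv}, and its rate lies in a finite set. If it grows exponentially, the two sides are equivalent by Step~1, and we are done.

\smallskip
{\bf Step 3: the polynomial case.} Now no factor comes from a pseudo-Anosov vertex. Factors at big vertices are bounded, except possibly the first and the last. These two satisfy $\ell(z)\sim\ell_x(z)\preceq\ell(s^nt^{-n})$, so we can remove them. Let $\pi_n$ be the remaining product, and $\nu_n$ the number of factors. By \eqref{eq:sandwich} and Lemma~\ref{lem:small}(3), it suffices to show that, for each large $i$,
\begin{equation}\label{eq:lines}
\sum_z|\tau_i(z)|\ \preceq\ |\varphi^i(\pi_n)|_T+\nu_n ,
\end{equation}
where the sum is over the factors at line vertices.

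Each $\tau_i(z_j)$ is a polynomial in $j$. Fix a large $j_0$, and call a factor \emph{long} if this polynomial is non-constant and $j\geq j_0$. The factorisation of $\varphi^i(\pi_n)$ gives a path in $T$. A long factor contributes a segment of length $|\tau_i(z_j)|$ in a line, and every other contribution has bounded length. By periodicity, consecutive long factors are separated by boundedly many others.

Consider two consecutive long factors. Their lines are those of a pair of groups that is $G$--conjugate to $(\varphi^m(E),\varphi^m(E'))$. Here $E\neq E'$ is one of finitely many pairs of line groups, and $m$ is large when $j_0$ is. As $\langle E,E'\rangle$ is not small, its commutator subgroup contains an active element. The image of this element under $\varphi^m$ is hyperbolic for large $m$, so the two lines are distinct. The lines lie in finitely many $G$--orbits, so their overlap is bounded, by Lemma~\ref{lem:raag}(3).

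Thus the backtracking between consecutive long segments is bounded independently of $j_0$, once $j_0$ is large, while their lengths tend to infinity with $j_0$. Since $T$ is a tree, for large $j_0$ the distance from the start of the first long segment to the end of the last is at least half the sum of their lengths. The rest of the path has length $\preceq\nu_n$. This proves \eqref{eq:lines}.

\smallskip
{\bf Step 4: stable lengths.} Let $g\in V$. If $g$ fixes a line vertex, then $\ell_\infty(s^ngs^{-n})$ is equivalent to the norm of an orbit in $E/K(E)$. It is bounded if $g$ fixes a non-growing vertex, or is peripheral at a pseudo-Anosov one. For other elements of a pseudo-Anosov vertex group, it is equivalent to $\lambda^{kn}$ by (b).

If $g$ is hyperbolic in $J$, let $e_0,\dots,e_m=ge_0$ be consecutive edges of its axis. Set $u:=t_{e_0}$ and $t_{e_m}:=gug^{-1}$. Then $s^ngs^{-n}$ is conjugate to
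\[ u^ngu^{-n}=\Big(\prod_{i<m}t_{e_i}^nt_{e_{i+1}}^{-n}\Big)\,g .\]
The estimates of Steps~2 and~3 apply to all powers of this product, with uniform constants. So its stable length is equivalent to $\sum_i\ell(t_{e_i}^nt_{e_{i+1}}^{-n})$, which is PolExp with rate in a finite set.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem~\ref{thm:good}]
Suppose that $M=G\rtimes_\varphi\Z$ is not good. As long as $V=M\cap G$ splits over a closed inert subgroup, Lemma~\ref{lem:adapted} and Proposition~\ref{prop:inert} let us replace $M$ with a group $M_x$ that is not good either. Each such step blows up a splitting of $G$, and the edge groups stay closed in $G$ by Lemmas~\ref{lem:small}(1) and~\ref{lem:intersect}(1). By Proposition~\ref{prop:acc}, the process stops. So it suffices to show that $M$ is good when $V$ has finite type and is one-ended. By Remark~\ref{rmk:degenerate}, we can assume that $V$ is not small.

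Let $\mc R$ be the tree of Proposition~\ref{prop:surfaces}. By Lemma~\ref{lem:intersect} and Proposition~\ref{prop:acc}, some saturated splitting $\mc N$ with universally elliptic edge groups dominates all such splittings. If there are none, let $\mc N$ be a point. The group $M$ permutes the big vertex groups of $\mc N$, so it acts on $\mc N_c$.

We blow up $\mc R$ to a $V$--tree $\widehat{\mc R}$. At point vertices we use $\mc N$. At a surface vertex, the stabiliser in $M$ induces a cyclic group of mapping classes, and we use its Nielsen--Thurston reduction curves, replacing each one-sided curve by the boundary of its neighbourhood. All new edge groups are active. After passing to finite index, $M$ permutes the big vertex groups of $\widehat{\mc R}$, and acts on each subsurface trivially or by pseudo-Anosovs. In the first case the vertex group is non-growing, since translation length in $T$ depends only on the coset of the fibre.

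The other big vertex groups have the form $R=P\cap V_y$, with $P$ a point group and $y$ a vertex of $\mc N$. We show that they are non-growing as well. Note that $R$ is universally elliptic: $P$ is elliptic in the one-edge saturated splittings over flexible groups, and $V_y$ is elliptic in the others. Each active edge group incident to $R$ lies in a line group normalised by an element of non-zero height, because $M$ acts on $\mc R$ and $\mc N_c$. So Proposition~\ref{prop:rigid} applies, with $\mc D$ representing these edge groups.

If it gave a splitting of $R$, this would extend to a one-edge splitting $S$ of $V$ in which $R$ is not elliptic. By Lemma~\ref{lem:intersect} and Proposition~\ref{prop:surfaces}(2), the edge group would be closed inert or saturated in $V$. The first case contradicts one-endedness. In the second, $S_c$ is a saturated splitting in which $R$ is not elliptic, which is also impossible. So $R$ is non-growing.

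Collapsing the active edges of $\widehat{\mc R}$ gives the same tree as collapsing those of $\mc R$, so $M$ acts on it. By Proposition~\ref{prop:inert}, it suffices to show that $M'$ is good whenever $M'$ is the stabiliser of one of its vertices and $V'=M'\cap G$ is not small. The group $V'$ acts on a subtree of $\widehat{\mc R}$ with active edge groups, and $M'$ permutes the big vertex groups of this subtree. They all occur in the $V'$--minimal subtree. If the latter is a point, let $J$ be this point. Otherwise let $J$ be its tree of cylinders, on which $M'$ acts by Lemma~\ref{lem:cyl}. In both cases $J$ satisfies the hypotheses of Proposition~\ref{prop:growth}, so $M'$ is good.
\end{proof}

\begin{thebibliography}{CHHL25}

\bibitem[AM15]{AM}
Yago Antol\'in and Ashot Minasyan.
\newblock Tits alternatives for graph products.
\newblock {\em J. Reine Angew. Math.}, 704:55--83, 2015.

\bibitem[Bel06]{Bell}
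Jason~P. Bell.
\newblock A generalised Skolem--Mahler--Lech theorem for affine varieties.
\newblock {\em J. London Math. Soc. (2)}, 73(2):367--379, 2006.

\bibitem[BFH00]{BFH}
Mladen Bestvina, Mark Feighn, and Michael Handel.
\newblock The Tits alternative for $\mathrm{Out}(F_n)$. I. Dynamics of exponentially-growing automorphisms.
\newblock {\em Ann. of Math. (2)}, 151(2):517--623, 2000.

\bibitem[BH92]{BH}
Mladen Bestvina and Michael Handel.
\newblock Train tracks and automorphisms of free groups.
\newblock {\em Ann. of Math. (2)}, 135(1):1--51, 1992.

\bibitem[CHHL25]{CHHL}
R\'emi Coulon, Arnaud Hilion, Camille Horbez, and Gilbert Levitt.
\newblock PolExp growth for automorphisms of toral relatively hyperbolic groups.
\newblock {\em arXiv:2512.05569}, 2025.

\bibitem[CM87]{CM}
Marc Culler and John~W. Morgan.
\newblock Group actions on $\R$--trees.
\newblock {\em Proc. London Math. Soc. (3)}, 55(3):571--604, 1987.

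\bibitem[Cou22]{Coulon}
R\'emi Coulon.
\newblock Examples of groups whose automorphisms have exotic growth.
\newblock {\em Algebr. Geom. Topol.}, 22(4):1497--1510, 2022.

\bibitem[Dav08]{Davis}
Michael~W. Davis.
\newblock {\em The geometry and topology of Coxeter groups}.
\newblock Princeton University Press, 2008.

\bibitem[Dun79]{Dun}
Martin~J. Dunwoody.
\newblock Accessibility and groups of cohomological dimension one.
\newblock {\em Proc. London Math. Soc. (3)}, 38(2):193--215, 1979.

\bibitem[Fio25]{Fio25}
Elia Fioravanti.
\newblock Growth of automorphisms of virtually special groups.
\newblock {\em arXiv:2501.12321}, 2025.

\bibitem[Fio26]{Fio26}
Elia Fioravanti.
\newblock Automorphism growth and group decompositions.
\newblock {\em arXiv:2603.11115}, 2026.

\bibitem[FM15]{FM}
Stefano Francaviglia and Armando Martino.
\newblock Stretching factors, metrics and train tracks for free products.
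\newblock {\em Illinois J. Math.}, 59(4):859--899, 2015.

\bibitem[FP06]{FP}
Koji Fujiwara and Panos Papasoglu.
\newblock JSJ-decompositions of finitely presented groups and complexes of groups.
\newblock {\em Geom. Funct. Anal.}, 16(1):70--125, 2006.

\bibitem[GL11]{GL11}
Vincent Guirardel and Gilbert Levitt.
\newblock Trees of cylinders and canonical splittings.
\newblock {\em Geom. Topol.}, 15(2):977--1012, 2011.

\bibitem[GL17]{GL17}
Vincent Guirardel and Gilbert Levitt.
\newblock JSJ decompositions of groups.
\newblock {\em Ast\'erisque}, (395), 2017.

\bibitem[Gui08]{Gui}
Vincent Guirardel.
\newblock Actions of finitely generated groups on $\R$--trees.
\newblock {\em Ann. Inst. Fourier}, 58(1):159--211, 2008.

\bibitem[HW08]{HW08}
Fr\'ed\'eric Haglund and Daniel~T. Wise.
\newblock Special cube complexes.
\newblock {\em Geom. Funct. Anal.}, 17(5):1551--1620, 2008.

\bibitem[HW10]{HW10}
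Fr\'ed\'eric Haglund and Daniel~T. Wise.
\newblock Coxeter groups are virtually special.
\newblock {\em Adv. Math.}, 224(5):1890--1903, 2010.

\bibitem[Lev09]{Levitt}
Gilbert Levitt.
\newblock Counting growth types of automorphisms of free groups.
\newblock {\em Geom. Funct. Anal.}, 19(4):1119--1146, 2009.

\bibitem[Lym22]{Lyman}
Rylee~A. Lyman.
\newblock Train track maps on graphs of groups.
\newblock {\em Groups Geom. Dyn.}, 16(4):1389--1422, 2022.

\bibitem[MS84]{MS}
John~W. Morgan and Peter~B. Shalen.
\newblock Valuations, trees, and degenerations of hyperbolic structures. I.
\newblock {\em Ann. of Math. (2)}, 120(3):401--476, 1984.

\bibitem[Thu88]{Thurston}
William~P. Thurston.
\newblock On the geometry and dynamics of diffeomorphisms of surfaces.
\newblock {\em Bull. Amer. Math. Soc. (N.S.)}, 19(2):417--431, 1988.

\end{thebibliography}

\end{document}
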